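\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\mathrm{div}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Yau's conjecture on nodal volumes for almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Yau's conjecture on the size of nodal sets for almost every metric in every conformal class of a closed manifold. Precisely, for $2\le r<\infty$ there is a prevalent set of $\mC^r$ conformal factors for which every Laplace eigenfunction has nodal volume comparable to $\sqrt\lambda$, and is positive and negative on sets of comparable volume. The same holds almost surely for suitable $\mC^\infty$ random perturbations of any smooth metric. For a prevalent $\mC^\infty$ conformal factor we obtain the upper bound up to an arbitrarily slowly growing factor.

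The main step is a weighted Kac-Rice estimate for the ratio of two values of an eigenfunction, regarded as a function of the metric. It shows that, for a prevalent $\mC^r$ metric, the doubling index at the wavelength scale is everywhere $O(\log\lambda)$.
\end{abstract}
\maketitle
\tableofcontents

\subsection{Overview}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $u\neq0$ be a real solution of $\Delta u+\lambda u=0$, with $\lambda>0$. Yau \cite{Yau} conjectured that, if $g$ is smooth, then
\begin{equation}\label{eq:Y}\tag{Y}
C^{-1}\sqrt\lambda\le \mH^{n-1}(\{u=0\})\le C\sqrt\lambda,
\end{equation}
where $C$ depends only on $(M,g)$. Donnelly and Fefferman \cite{DF1} proved this for real analytic metrics. For such metrics they also showed that
\begin{equation}\label{eq:S}\tag{S}
\vol\{u>0\}\ge C^{-1},\qquad \vol\{u<0\}\ge C^{-1}.
\end{equation}
The validity of \eqref{eq:S} without analyticity is known as the quasi-symmetry conjecture; see \cite{NPS} for an estimate with a logarithmic loss on surfaces.

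For smooth metrics, the lower bound in \eqref{eq:Y} is a theorem of Logunov \cite{Lo2}. The published upper bounds that we know are the following. Hardt and Simon \cite{HS} obtained $\lambda^{C\sqrt\lambda}$, which Logunov \cite{Lo1} improved to $C\lambda^{\alpha(n)}$ with $\alpha(n)>\frac12$. On surfaces, the exponent $\frac34$ of \cite{DF2,Dong} was slightly lowered in \cite{LM1}. Hezari \cite{Hez} treated Gevrey and quasianalytic metrics.

Our subject is the behaviour of a typical metric. Uhlenbeck \cite{Uh} used transversality to show that generically the spectrum is simple and the nodal sets are regular, but her argument gives no estimate. The Kac-Rice formula gives the order $\sqrt\lambda$ for random linear combinations of eigenfunctions \cite{Be,Ze}, but these are not eigenfunctions when the spectrum is simple. We know of no earlier bound for typical metrics that improves on the bounds valid for all of them.

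We show that \eqref{eq:Y} and \eqref{eq:S} hold for almost every metric, in every dimension and for all eigenfunctions at once (Theorem \ref{thm:main} and Corollary \ref{cor:prev}). ``Almost every'' refers to prevalence \cite{HSY}, as in the work of Kaloshin and Hunt on periodic points \cite{KH} and of Drach and Kaloshin on length spectra \cite{DK}.

\begin{remark}[On the method]
In \cite{St}, Stecconi counts the transverse intersections of a random map with a submanifold by making the submanifold a leaf of a foliation, applying the area formula, and exchanging the integrals. Each intersection may carry a weight depending on the whole map. Our estimate resembles this scheme: we apply the area formula, with a weight, to the curve
\[
\tau\mapsto u_\tau(x)/u_\tau(y),
\]
where $u_\tau$ is the $k$-th eigenfunction after a bump of height $\tau$ has been added to the metric near $y$. The weight retains only the quantitatively transverse intersections and cancels their Jacobian. We need only the one-dimensional area formula, so the continuity hypotheses of \cite{St} are not required.

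Transversality holds because the bump scatters the eigenfunction. The scattered wave is proportional to $u(y)$, however small that is, and it reaches many points within $\log\lambda$ wavelengths of $y$. Hence $u$ is unlikely to be much smaller there than at $y$. The resulting bound on growth is strong enough to compare $u$ with polynomials, with the help of \cite{Lo1,LM2}.
\end{remark}

\subsection{Structure of the paper}
Sections \ref{sec:intro} and \ref{sec:main} describe the setting and state the results. Section \ref{sec:gap} separates the eigenvalues, Section \ref{sec:KR} contains the Kac-Rice estimate, and Section \ref{sec:doub} deduces the bound on growth. Section \ref{sec:proof} turns that bound into \eqref{eq:Y} and \eqref{eq:S}. The results on unique continuation that we quote are stated in Appendix \ref{app:uc}, and Appendix \ref{app:poly} contains a lemma on polynomials.

\section{Introduction}\label{sec:intro}
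\subsection{Notations}
\begin{enumerate}[$\bullet$]
\item We embed $M$ smoothly in a Euclidean space. Distances, balls $B(p,r)$ and $\mC^r$ norms on $M$ refer to the induced Riemannian metric. The symbols $\Delta$, $\nabla$ and $\int$ refer to the metric $g$ under study.
\item The eigenvalues of $g$ are $0=\lambda_0<\lambda_1\le\cdots$, with $L^2$-orthonormal eigenfunctions $u_k$. We put $\gap_k=\min(\lambda_k-\lambda_{k-1},\lambda_{k+1}-\lambda_k)$. When $k$ is understood, $u=u_k$, $\lambda=\lambda_k$ and $\mu=\sqrt\lambda$.
\item The \emph{lift} of $u$ is the harmonic function $U(x,t)=e^{\mu t}u(x)$ on $M\times\R$ (compare \cite{Lin}).
\item The positive constants $c,C$ may change from line to line. They never depend on $k$ or on points of $M$. In the proofs, $k$ is always large.
\item A subset of $\mC^r(M)$ is \emph{prevalent} if it contains a Borel set $\mathcal G$ with the following property: there is a random function $\f\in\mC^r(M)$, with compactly supported law, such that $\P\{f+\f\in\mathcal G\}=1$ for every $f\in\mC^r(M)$.
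\end{enumerate}

\subsection{The random metric}
Fix a smooth function $0\le\chi\le1$ on the ambient space, equal to $1$ on the unit ball and supported in the ball of radius $2$. For $j\ge1$, let $Z_j\subset M$ be a maximal $2^{-j}$-separated set for the ambient distance. The functions $\psi_{j,z}(x)=\chi(2^j(x-z))$, $z\in Z_j$, are the \emph{bumps of level $j$}. There are at most $C2^{nj}$ of them, and their supports have bounded overlap.

\begin{defi}\label{def:metric}
A function $\omega\colon[1,\infty)\to[3,\infty)$ is \emph{admissible} if it is nondecreasing and $\omega(2t)\le2\omega(t)$. Given such a function and a $\mC^2$ metric $g_0$, we set
\[
\f=\sum_{j\ge1}2^{-j\omega(j)}\sum_{z\in Z_j}\xi_{j,z}\psi_{j,z},\qquad g=e^{2\f}g_0,
\]
where the $\xi_{j,z}$ are independent and uniform on $[-1,1]$.
\end{defi}

For every integer $r\ge0$ we have
\begin{equation}\label{eq:Cr}
\|\f\|_{\mC^r}\le C_r\sum_j2^{j(r-\omega(j))}.
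\end{equation}
Thus the law of $\f$ has compact support in $\mC^r(M)$ if $\omega\equiv r+1$, and in $\mC^\infty(M)$ if $\omega$ is unbounded. Unbounded admissible functions can grow as slowly as we please.

The possible metrics $g$ are uniformly equivalent to $g_0$ and bounded in $\mC^2$. The min-max principle, Schauder estimates and interpolation give, uniformly in $g$,
\begin{equation}\label{eq:schauder}
\lambda_k\asymp k^{2/n},\qquad \|v\|_{\mC^2}\le k^C\big(\|v\|_{L^2}+\|(\Delta+\lambda_k)v\|_{\mC^1}\big).
\end{equation}
In particular, $\|u_k\|_{\mC^2}\le k^C$. Throughout the paper we use the deterministic quantities
\[
L=L_k=\omega(\log k)\log k,\qquad \rho=\rho_k=L\,k^{-1/n}.
\]
They satisfy $3\log k\le L\le C(\log k)^2$ and $\mu\rho\asymp L$. Moreover, admissibility implies that
\begin{equation}\label{eq:amp}
2^{-j\omega(j)}\ge e^{-C_aL}\qquad\text{whenever } j\le a\log k.
\end{equation}

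\section{The main result}\label{sec:main}

\begin{thm}\label{thm:main}
Let $g_0$ be any $\mC^2$ metric on $M$, let $\omega$ be admissible, and let $g$ be the random metric of Definition \ref{def:metric}.
\begin{enumerate}[$(i)$]
\item There is $\beta>0$ such that, almost surely, for some $C$, every eigenfunction with eigenvalue $\lambda_k$, $k\ge3$, satisfies
\[
\mH^{n-1}(\{u=0\})\le C\sqrt{\lambda_k}\ \omega(\log k)^\beta.
\]
\item If $\omega$ is bounded, then almost surely there is $C$ such that \eqref{eq:Y} and \eqref{eq:S} hold for all nonconstant eigenfunctions of $g$.
\item If $g_0$ is smooth, there is a sequence $\omega_0(j)\to\infty$ such that the conclusion of $(ii)$ holds whenever $\omega(j)\le\omega_0(j)$ for all large $j$. This includes unbounded functions $\omega$, for which $g$ is smooth.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:prev}
Let $g_0$ be any $\mC^2$ metric on $M$.
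\begin{enumerate}[$(i)$]
\item For every integer $r\ge2$, the set of $f\in\mC^r(M)$ such that $e^{2f}g_0$ satisfies \eqref{eq:Y} and \eqref{eq:S} is prevalent.
\item Let $\Theta\ge1$ be any function with $\Theta(\lambda)\to\infty$. For a prevalent $f\in\mC^\infty(M)$, all eigenfunctions of $e^{2f}g_0$ satisfy $\mH^{n-1}(\{u=0\})\le C\sqrt\lambda\,\Theta(\lambda)$, for some $C=C(f)$.
\end{enumerate}
\end{cor}

\begin{remark}[What is not proved]
We make no claim about every metric. Also, the smooth perturbation in Theorem \ref{thm:main}$(iii)$ is chosen after $g_0$, while prevalence in $\mC^\infty(M)$ requires one perturbation for all smooth conformal factors. This is the origin of the factor $\Theta$, and we do not know whether it can be removed.
\end{remark}

\subsection{Gaps and doubling}
Probability enters only through the next two statements, which hold in the setting of Theorem \ref{thm:main}.

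\begin{prop}\label{prop:gap}
For large $k$ and all $\e>0$, we have $\P\{\lambda_{k+1}-\lambda_k\le\e\}\le e^{CL}\e$. Consequently, almost surely $\gap_k\ge e^{-CL}$ for all large $k$.
\end{prop}

\begin{thm}\label{thm:doub}
Almost surely there is $C$ such that, for all large $k$ and all $p\in M$,
\begin{equation}\label{eq:doub}
\sup_{B(p,2\rho)}|u_k|\le e^{CL}\sup_{B(p,\rho)}|u_k|.
\end{equation}
\end{thm}

\begin{remark}
For bounded $\omega$, the theorem and \ref{F5} of Appendix \ref{app:uc} bound the doubling index by $C\log\lambda$ on every ball of radius at most $\lambda^{-1/2}\log\lambda$. For an arbitrary metric, the bound $C\sqrt\lambda$ of \cite{DF1} cannot be improved, as the spherical harmonics $\mathrm{Re}(x_1+ix_2)^m$ show. So Theorem \ref{thm:doub} is false without the words ``almost surely''.
\end{remark}

\section{Proof of Proposition \ref{prop:gap}}\label{sec:gap}

We show that a small gap produces an approximate corner in a concave function of one coefficient. We may assume that $\e\le k^{-C_1}$ for a large constant $C_1$, since otherwise the estimate is trivial.

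For a bump $\psi$, let $g_\tau=e^{2\tau\psi}g$. The energy and mass forms of $g_\tau$ are
\[
a_\tau(v)=\int e^{(n-2)\tau\psi}|\nabla v|^2,\qquad b_\tau(v)=\int e^{n\tau\psi}v^2.
\]
For a subspace $E\subset H^1(M)$ of dimension $k+1$, let $T_E(\tau)$ be the trace of $a_\tau|_E$ with respect to $b_\tau|_E$. By Ky Fan's principle,
\[
S(\tau):=\sum_{i=0}^k\lambda_i(g_\tau)=\min_ET_E(\tau).
\]
For $|\tau|\le2$ we may restrict the minimum to subspaces contained in the span of the first $k+2$ eigenfunctions of some $g_{\tau_0}$, $|\tau_0|\le2$. On these, $a_\tau\le Ck^{2/n}b_\tau$. Since $0\le\psi\le1$, it follows that $|T_E'|,|T_E''|\le\Lambda:=Ck^{1+2/n}$ on $[-2,2]$. Hence $\tilde S(\tau)=S(\tau)-\Lambda\tau^2$ is concave and $5\Lambda$-Lipschitz there.

\subsection{A small gap gives two slopes}
Suppose that $\lambda_{k+1}-\lambda_k\le\e$ for $g$. Let $(v_1,v_2)$ be one of the two pairs
\[
(u_k,u_{k+1}),\qquad \tfrac1{\sqrt2}(u_k+u_{k+1},\,u_k-u_{k+1}),
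\]
and put $w=v_1^2-v_2^2$. Since $|u_k^2-u_{k+1}^2|+|2u_ku_{k+1}|\ge u_k^2+u_{k+1}^2$, we can choose the pair so that $1\le\|w\|_{L^1}\le2$.

Let $E_i$ be the span of $u_0,\dots,u_{k-1},v_i$. Then $T_{E_i}(0)\le S(0)+\e$. Both forms are diagonal in these bases at $\tau=0$, so $T_{E_1}'(0)-T_{E_2}'(0)=\int\psi q$, where
\[
q=(n-2)\big(|\nabla v_1|^2-|\nabla v_2|^2\big)-n\big(a_0(v_1)v_1^2-a_0(v_2)v_2^2\big).
\]
From $|\nabla v|^2=\frac12\Delta(v^2)-v\Delta v$ we get
\[
q=\tfrac{n-2}2\Delta w-2\lambda_kw+O(\e k^C).
\]
Therefore $\int qw\le-2\lambda_k\|w\|_{L^2}^2+\e k^C\le-c$, which gives $\max|q|\ge c$. The function $q$ is $k^C$-Lipschitz. So, at a deterministic level $j\le C\log k$, there is a bump $\psi$ with
\begin{equation}\label{eq:slopes}
|T_{E_1}'(0)-T_{E_2}'(0)|\ge\kappa:=k^{-C}.
\end{equation}

\subsection{Two slopes are unlikely}
Fix a bump $\psi$ of that level and condition on all the other coefficients of $\f$. Now let $\tau$ denote the coefficient of $\psi$. It is uniform on $[-\sigma,\sigma]$, where $e^{-CL}\le\sigma\le1$ by \eqref{eq:amp}. Let $I$ be the set of $\tau$ at which the situation above occurs with this bump, and put $\eta=4\e/\kappa\le1$.

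For $\tau\in I$, we bound $S(\tau+\eta)$ by the trace with the smaller slope and $S(\tau-\eta)$ by the other one. By \eqref{eq:slopes},
\[
2\tilde S(\tau)-\tilde S(\tau+\eta)-\tilde S(\tau-\eta)\ge\kappa\eta-2\e=2\e.
\]
The left hand side is nonnegative for every $\tau\in[-1,1]$, by concavity. Its integral over $[-1,1]$ is at most $10\Lambda\eta^2$, by the Lipschitz bound. Thus $|I|\le80\Lambda\kappa^{-2}\e$.

Dividing by $2\sigma$ and summing over the at most $k^C$ bumps of level $j$ proves the first assertion. The second follows from the Borel--Cantelli lemma, because $\sum_ke^{-L_k}<\infty$. \qed

\section{The Kac-Rice estimate}\label{sec:KR}

In this section $a\ge1$ is a fixed integer. The constants may depend on $a$, but they are uniform in $g$.

\begin{defi}
A point $y\in M$ is \emph{$a$-regular} (for $g$ and $k$) if $\gap_k\ge e^{-aL}$, $u(y)\neq0$ and
\[
\|u\|_{\mC^2(B(y,k^{-a}))}\le k^a|u(y)|.
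\]
\end{defi}

Let $j=\lceil4a\log_2k\rceil$. For each $y\in M$ we choose, measurably and independently of $g$, a bump $\psi_y$ of level $j$ with $\psi_y(y)=1$. It is supported in $B(y,Ck^{-4a})$. Let $u_\tau$ be the $k$-th eigenfunction of $e^{2\tau\psi_y}g$. When $y$ is $a$-regular and $\tau$ is small, define
\[
X_{x,y}(\tau)=\frac{u_\tau(x)}{u_\tau(y)}.
\]
This ratio does not depend on the normalization of $u_\tau$.

\subsection{Variation of the eigenfunction}
What matters in the next lemma is that the change of $u$ is proportional to $|u(y)|$, which a priori could be exponentially small.

\begin{lemma}\label{lem:pert}
Let $y$ be $a$-regular and $\psi=\psi_y$. With a suitable normalization, $u_\tau$ and its eigenvalue extend holomorphically to a disc $|\tau|\le e^{-CL}$, on which
\[
\|u_\tau-u\|_{\mC^2}\le\tfrac12|u(y)|.
\]
Their derivatives $v$ and $\lambda'$ at $\tau=0$ satisfy
\begin{gather}
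-(\Delta+\lambda)v=\lambda'u+h,\qquad h:=(n-2)\nabla\psi\cdot\nabla u+2\lambda\psi u,\label{eq:v}\\
\|v\|_\infty\le e^{CL}|u(y)|,\qquad|\lambda'|\le k^Cu(y)^2.\label{eq:vbound}
\end{gather}
\end{lemma}
\begin{proof}
The Laplacian of $e^{2\tau\psi}g$ is $e^{-2\tau\psi}(\Delta+(n-2)\tau\nabla\psi\cdot\nabla)$. Hence $u+f$, with $\int uf=0$, is an eigenfunction with eigenvalue $\lambda+\theta$ if and only if
\begin{equation}\label{eq:eig}
-(\Delta+\lambda)f=\theta(u+f)+H(u+f),
\end{equation}
where $H=(n-2)\tau\nabla\psi\cdot\nabla+(\lambda+\theta)(e^{2\tau\psi}-1)$.

Let $\mathcal R$ be the inverse of $-(\Delta+\lambda)$ on $u^\perp$, extended by $\mathcal Ru=0$. By the gap condition and \eqref{eq:schauder}, it maps $\mC^1$ to $\mC^2$ with norm at most $e^{CL}$. Equation \eqref{eq:eig} says that $(\theta,f)$ is a fixed point of
\[
\Psi(\theta,f)=\Big(-\int uH(u+f),\ \mathcal R\big(\theta f+H(u+f)\big)\Big).
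\]
We regard $\Psi$ as a map of $\mathbb C\times\mC^2(M,\mathbb C)$, depending holomorphically on $\tau$.

When $|\tau|,|\theta|,\|f\|_{\mC^2}\le1$, its differential has norm at most $e^{CL}(|\tau|+|\theta|+\|f\|_{\mC^2})$. Moreover, $Hu$ involves only the values of $u$ on the support of $\psi$. So the regularity of $y$ gives
\[
\|\Psi(0,0)\|\le e^{CL}|\tau||u(y)|.
\]
Choose $C_1$ large and then $C_2$ much larger. For $|\tau|\le e^{-C_2L}$, the map $\Psi$ is a $\frac12$-contraction of the ball of radius $e^{-C_1L}$. Its fixed point is holomorphic in $\tau$ and has norm at most $2\|\Psi(0,0)\|\le\frac12|u(y)|$.

For real $\tau$ the eigenvalues $\lambda_{k\pm1}$ move by at most $C\lambda|\tau|$, by min-max. Therefore $\lambda+\theta$ is the $k$-th eigenvalue, and it is simple. Differentiating \eqref{eq:eig} gives \eqref{eq:v}. Cauchy's estimate bounds $v$, and the identity $\lambda'=-\int uh$ bounds $\lambda'$.
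\end{proof}

\subsection{The weighted count}
For an integer $b\ge1$ and $0<\e\le1$, consider the random set
\[
\Sigma_k(a,b,\e)=\left\{(x,y)\in M\times M\colon\ \begin{aligned}&y\text{ is $a$-regular},\\ &|X_{x,y}(0)|\le\e,\ \ |X_{x,y}'(0)|\ge e^{-bL}\end{aligned}\right\}.
\]
We measure it with the volume induced by the embedding of $M$.

\begin{prop}\label{prop:KR}
For large $k$, we have $\E\,\vol(\Sigma_k(a,b,\e))\le e^{CL}\e$, where $C=C(a,b)$.
\end{prop}
\begin{proof}
Fix $(x,y)$ and condition on all the coefficients of $\f$ except the coefficient $\tau$ of $\psi_y$. By \eqref{eq:amp}, $\tau$ is uniform on $[-\sigma,\sigma]$ with $e^{-CL}\le\sigma\le1$. Let $X(\tau)$ be the corresponding value of $u_k(x)/u_k(y)$, and let $J$ be the set of $\tau$ for which $(x,y)\in\Sigma_k(a,b,\e)$.

By Lemma \ref{lem:pert}, $X$ is holomorphic and bounded by $3$ on a disc of radius $e^{-CL}$ around each $\tau\in J$. So $|X''|\le e^{CL}$ on the disc of half the radius. Since $|X'(\tau)|\ge e^{-bL}$, the function $X$ is strictly monotone on $[\tau-\eta,\tau+\eta]$, for some $\eta=e^{-CL}$. Consequently, each level set $\{X=s\}$ contains at most $3/\eta$ points of $J$.

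The area formula with the weight $1_J/|X'|$ now gives
\[
|J|=\int_{-\e}^{\e}\ \sum_{\tau\in J,\ X(\tau)=s}\frac1{|X'(\tau)|}\ ds\le\frac{6\e\,e^{bL}}{\eta}.
\]
Dividing by $2\sigma$, we find $\P\{(x,y)\in\Sigma_k(a,b,\e)\}\le e^{CL}\e$. Tonelli's theorem concludes the proof.
\end{proof}

By Markov's inequality and the Borel--Cantelli lemma, there are numbers $K(a,b)\ge b$ such that, almost surely, for all positive integers $a$ and $b$,
\begin{equation}\label{eq:BC}
\vol\big(\Sigma_k(a,b,e^{-K(a,b)L})\big)\le k^{-b}\qquad\text{for all large }k.
\end{equation}

\section{Transversality: Proof of Theorem \ref{thm:doub}}\label{sec:doub}

\subsection{The scattered wave}
We must show that $X_{x,y}$ is often transverse to $0$. For this we test equation \eqref{eq:v} against a local solution of the Helmholtz equation.

\begin{lemma}\label{lem:W}
For every $y\in M$ there is a solution $W$ of $(\Delta+\lambda)W=0$ on $B(y,\rho)$ with $W(y)=1$ and $\nabla W(y)=0$, whose derivatives of order $i\le2$ are bounded by $C\mu^i$.
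\end{lemma}
\begin{proof}
Take coordinates centered at $y$ in which $g(y)$ is Euclidean, and dilate them by $\mu$. Our ball is then contained in a Euclidean ball $\mathcal B$ of radius $CL$. The equation becomes $(\Delta_0+1+\mathcal E)W=0$, where $\Delta_0$ is the flat Laplacian and $\mathcal E\colon\mC^{2,1/2}(\overline{\mathcal B})\to\mC^{0,1/2}(\overline{\mathcal B})$ has norm at most $CL/\mu$.

The operator $\Delta_0+1$ has a right inverse $\Phi$ between these spaces, of norm at most $L^C$: extend the datum with compact support, convolve it with a real fundamental solution, and use interior Schauder estimates. Since $L^C/\mu\to0$, each bounded solution $W_0$ of the flat equation on $\R^n$ gives a solution $(1+\Phi\mathcal E)^{-1}W_0$ of ours, which differs from $W_0$ by $o(1)$ in $\mC^2$. Apply this to $\cos x_1,\sin x_1,\dots,\sin x_n$ and take the linear combination with the required $1$-jet at the origin.
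\end{proof}

\begin{lemma}\label{lem:transv}
For every $a$ there are $a',c,C$ with the following property. Let $y$ be $a$-regular, with $|u(y)|\le k^{-a'}$, and let $\dist(p,y)\le3\rho$. Then
\[
\vol\big\{x\in B(p,\rho)\colon|X_{x,y}(0)|+|X_{x,y}'(0)|\ge e^{-CL}\big\}\ge c\rho^n.
\]
\end{lemma}
\begin{proof}
We keep the notation of Lemmas \ref{lem:pert} and \ref{lem:W}. Integration by parts gives
\[
\int Wh=\int\psi\,\big(n\lambda Wu-(n-2)\nabla W\cdot\nabla u\big).
\]
On the support of $\psi$ we have $Wu=(1+o(1))u(y)$ and $|\nabla W||\nabla u|\le C\lambda k^{-3a}|u(y)|$. Thus $|\int Wh|\ge k^{-C}|u(y)|$.

Let $\zeta$ be a standard cutoff, equal to $1$ on $B(y,\rho/4)$ and supported in $B(y,\rho/2)$. By \eqref{eq:v},
\[
-\int v\,(\Delta+\lambda)(\zeta W)=\lambda'\int\zeta Wu+\int Wh.
\]
The first term on the right is at most $k^Cu(y)^2$ in absolute value, so it is negligible if $a'$ is large. The function $(\Delta+\lambda)(\zeta W)$ is bounded by $k^C$ and vanishes outside $\Omega=B(y,\rho/2)\setminus B(y,\rho/4)$. Therefore
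\begin{equation}\label{eq:flux}
\sup_\Omega|v|\ge k^{-C}|u(y)|.
\end{equation}

Next, consider the derivative of the lift with respect to $\tau$:
\[
V(x,t)=e^{\mu t}\Big(v(x)+\frac{\lambda'}{2\mu}\,t\,u(x)\Big).
\]
By \eqref{eq:v}, it is harmonic outside $\mathrm{supp}\,\psi\times\R$. By \eqref{eq:vbound}, $|V|\le e^{CL}|u(y)|$ for $|t|\le\rho$.

The set $B'=B(p,\rho)\setminus B(y,\rho/4)$ has volume at least $c\rho^n$. Suppose that $|v|+|u|\le\e|u(y)|$ on half of $B'$, where $\e\le1$. Then $|V|\le e^{CL}\e|u(y)|$ on the product of that half with $[-\rho,\rho]$. We apply \ref{F1} along chains of boundedly many overlapping balls of radius $c\rho$, centered in
\[
\big(B(y,5\rho)\setminus B(y,\rho/4)\big)\times\{0\}.
\]
This set is connected because $n\ge2$. We obtain $\sup_\Omega|v|\le e^{CL}\e^c|u(y)|$, and \eqref{eq:flux} forces $\e\ge e^{-CL}$.

Hence $|v|+|u|\ge e^{-CL}|u(y)|$ on at least half of $B'$. The lemma follows from \eqref{eq:vbound} and the identities
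\[
\frac{u(x)}{u(y)}=X_{x,y}(0),\qquad\frac{v(x)}{u(y)}=X_{x,y}'(0)+X_{x,y}(0)\frac{v(y)}{u(y)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:doub}}
Fix a metric $g$ for which \eqref{eq:BC} and the last assertion of Proposition \ref{prop:gap} hold. Let $p\in M$ and $m=\sup_{B(p,2\rho)}|u|$.

We first need the crude bound
\begin{equation}\label{eq:crude}
m\ge\exp(-k^{C_1}),
\end{equation}
a weak form of the doubling estimate of \cite{DF1}. To see it, normalize the lift so that its maximum modulus on $M\times[-1,1]$ is $1$. Its modulus is then $e^{-\mu}$ somewhere on $M\times\{0\}$. By \ref{F1}, its supremum on a ball of fixed radius around $(p,0)$ is at least $e^{-C\mu}$. Again by \ref{F1}, halving the radius replaces a lower bound $s$ with $(s/C)^{1/\gamma}$. After $O(\log k)$ halvings we get \eqref{eq:crude}.

Now we find regular points. Let $T=k^{C_1+2}$ and let $y_0$ maximize
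\[
|u(y)|\exp\big(-T\dist(y,B(p,2\rho))\big)
\]
over $M$. Then $|u(y_0)|\ge m$, and $\dist(y_0,p)\le\frac52\rho$ by \eqref{eq:crude}. Moreover, $|u|\le e|u(y_0)|$ on $B(y_0,1/T)$. Since $T\ge\mu$, Schauder estimates bound the derivatives of $u$ of order $i\le2$ by $CT^i|u(y_0)|$ on $B(y_0,1/(2T))$.

It follows that every point $y$ of the ball $Y=B(y_0,c/T)\subset B(p,3\rho)$ satisfies $|u(y)|\ge m/2$ and is $a$-regular. Here $a$ does not depend on $p$ or $k$. Let $a'$ be given by Lemma \ref{lem:transv}.

Suppose first that $|u(y)|>k^{-a'}$ for some $y\in Y$. The lift $U$ is bounded by $e^{CL}$ for $|t|\le C\rho$. Then \ref{F1} gives $\sup_{B(p,\rho)}|u|\ge e^{-CL}$. Since $m\le k^C$, this proves \eqref{eq:doub}.

Otherwise, Lemma \ref{lem:transv} applies to every $y\in Y$. So there is an integer $b$, independent of $p$ and $k$, such that
\[
|X_{x,y}(0)|+|X_{x,y}'(0)|\ge2e^{-bL}
\]
on a subset of $B(p,\rho)\times Y$ of volume greater than $k^{-b}$. Put $\e=e^{-K(a,b)L}\le e^{-bL}$. If $\sup_{B(p,\rho)}|u|\le\e m/2$, then $|X_{x,y}(0)|\le\e$ on $B(p,\rho)\times Y$. That subset would then lie in $\Sigma_k(a,b,\e)$, contradicting \eqref{eq:BC}. Hence $\sup_{B(p,\rho)}|u|>\e m/2$, which gives \eqref{eq:doub}. \qed

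\section{Proof of the main Theorem}\label{sec:proof}

We work in the coordinates of Appendix \ref{app:uc} and use its notation. Thus $d=n+1$, the lift solves $\dv(A\nabla U)=0$, and $N(U,Q)$ is its doubling index on a cube $Q$ of side $\ell(Q)$.

\subsection{Almost analytic coefficients}
\begin{defi}
We say that $A$ is \emph{$\delta$-analytic} on $Q$ if $|A-A'|\le\delta$ on $Q^*$, where $A'$ is a real symmetric matrix field that extends holomorphically, with $|A'|\le\sup|A|+1$, to the complex polydisc with the same center and real slice $Q^*$.
\end{defi}
This property passes to subcubes. From now on, $\delta$ is smaller than a suitable constant.

To \emph{normalize} a cube $q$ means to rescale it to the unit cube centered at $0$ and to divide $U$ by its maximum modulus on $B(0,10d)$. After this,
\begin{equation}\label{eq:norm}
\|U\|_{\mC^2(B(0,5d))}\le C,\qquad\sup_{B(0,1)}|U|\ge e^{-N(U,q)}.
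\end{equation}

\begin{lemma}\label{lem:approx}
Let $A$ be $\delta$-analytic on a normalized cube. For every $D\ge1$ there is a polynomial $P$ of degree at most $D$ such that $|U-P|\le C(\delta+e^{-cD})$ on $B(0,d)$.
\end{lemma}
\begin{proof}
Solve $\dv(A'\nabla U')=0$ in $B(0,4d)$, with $U'=U$ on the boundary. Then
\[
\dv(A'\nabla(U-U'))=\dv((A'-A)\nabla U),
\]
so $|U-U'|\le C\delta$ by the maximum principle for equations in divergence form \cite[Theorem 8.16]{GT}. By analytic regularity \cite{MN}, $U'$ extends holomorphically, with a uniform bound, to a fixed complex neighborhood of $\overline{B(0,d)}$. Bernstein's theorem approximates it on this ball by polynomials, with error $Ce^{-cD}$.
\end{proof}

\begin{prop}\label{prop:local}
There is $\beta>0$ such that, if $A$ is $\delta$-analytic on $Q$ and $N\ge\max(1,N(U,Q))$, then
\[
\mH^{d-1}(\{U=0\}\cap Q)\le CN\Big(1+\frac N{\log(1/\delta)}\Big)^\beta\ell(Q)^{d-1}.
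\]
\end{prop}
The recursion in the proof is Logunov's \cite{Lo1}. A related use of iteration to extend the analytic estimate appears in \cite{LMNN}.
\begin{proof}
For $s\ge1$, let $F(s)$ be the supremum of $\mH^{d-1}(\{U=0\}\cap q)/\ell(q)^{d-1}$ over all cubes $q\subset Q$ with $N(U,q)\le s$. Put $F(s)=0$ if there are none. The function $F$ is nondecreasing, and it is finite by \ref{F4}. For $s\ge2N_0$, \ref{F3} gives $F(s)\le\frac12F(s)+\nu F(s/2)$, that is,
\begin{equation}\label{eq:rec}
F(s)\le2\nu F(s/2).
\end{equation}
It is therefore enough to prove that
\begin{equation}\label{eq:linear}
F(s)\le Cs\qquad\text{for }1\le s\le c\log(1/\delta).
\end{equation}
The proposition then follows by iterating \eqref{eq:rec}, with $\beta=\log_2(2\nu)$.

Normalize a cube $q\subset Q$ with $N(U,q)\le s$. We may assume that $U$ vanishes somewhere in $q$. Then \eqref{eq:norm} gives $\sup_{B(0,d)}|\nabla U|\ge ce^{-s}$. Let
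\[
\eta=e^{-Ks},\qquad E=\{x\in q\colon|\nabla U(x)|\le\eta\}.
\]
By \ref{F2}, if $K$ is a large enough constant, the $(d-1)$-dimensional content of $E$ is less than $2^{-d}$. So $E$ is covered by cubes $q_i\subset q$ with $\sum_i\ell(q_i)^{d-1}\le\frac12$. As $N(U,q_i)\le s$, the zeros of $U$ in $E$ have measure at most $\frac12F(s)$.

The remaining zeros are quantitatively transverse. If $s\le c\log(1/\delta)$, Lemma \ref{lem:approx} gives a polynomial $P$ of degree at most $Cs$ with $|U-P|\le\eta^3$ on $B(0,d)$. Fix a line parallel to the $i$-th axis, and consider the zeros of $U$ in $q$ on this line at which $|\partial_iU|\ge\eta/\sqrt d$. By \eqref{eq:norm}, they are centers of disjoint intervals of length $c\eta$, at whose ends $U$ has opposite signs and modulus at least $c\eta^2>\eta^3$. Thus $P$ changes sign in each interval, and there are at most $Cs$ such zeros.

At every zero in $q\setminus E$, some $i$ satisfies $|\partial_iU|\ge|\nabla U|/\sqrt d$. There, the projection of the zero set along the $i$-th axis has Jacobian at least $1/\sqrt d$. By the area formula, the zeros in $q\setminus E$ have measure at most $Cs$. We conclude that $F(s)\le\frac12F(s)+Cs$, which is \eqref{eq:linear}.
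\end{proof}

\subsection{The upper bounds}\label{sub:upper}
Let $g$ satisfy \eqref{eq:doub}, with $\lambda_k$ simple, for all large $k$. Cover $M$ by at most $C\rho^{-n}$ coordinate cubes $Q_0$ of side $\ell=C_0\rho$, with bounded overlap, each containing a ball of radius $\rho$. Put $Q=Q_0\times[0,\ell]$. Iterating \eqref{eq:doub} and using $\mu\rho\le CL$, we get $\sup_{Q^*}|U|\le e^{CL}\sup_Q|U|$. By \ref{F5},
\begin{equation}\label{eq:NQ}
N(U,Q)\le CL.
\end{equation}
The zero set of $U$ is $\{u=0\}\times\R$, and $L/\rho\asymp\sqrt\lambda$. If $A$ is $\delta$-analytic on all these cubes, summing Proposition \ref{prop:local} over them gives
\begin{equation}\label{eq:upper}
\mH^{n-1}(\{u=0\})\le C\sqrt\lambda\,\Big(1+\frac L{\log(1/\delta)}\Big)^\beta.
\end{equation}
Freezing $A$ at the center of $Q$, we can always take $\delta=C\rho$, so that $\log(1/\delta)\ge c\log k$. This proves $(i)$ for large $k$.

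We claim that in cases $(ii)$ and $(iii)$ one can take
\begin{equation}\label{eq:delta}
\delta\le e^{-cL}.
\end{equation}
Then \eqref{eq:upper} is the upper bound in \eqref{eq:Y}. For bounded $\omega$ the claim is clear, because $L\le C\log k$.

In case $(iii)$, let $J=\lfloor\frac14\log_2(1/\rho)\rfloor\asymp\log k$ and $r=\lfloor\omega(J)\rfloor-1$. Splitting the sum \eqref{eq:Cr} at $j=J$, we find $\|\f\|_{\mC^i}\le C_i2^{Ji}$ for $i\le r$. By the chain rule, the derivatives of $A$ of order $i\le r$ are at most $\Gamma_i2^{Ji}$. The sequence $\Gamma_i$ can be taken nondecreasing, and it depends on $g_0$ but not on $\omega$. Define, for large $j$,
\[
\omega_0(j)=\max\{i\le j\colon\Gamma_i\le2^j\}.
\]
This tends to infinity. If $\omega(J)\le\omega_0(J)$, the derivatives of $A$ of order $1\le i\le r$ are at most $2^{2Ji}\le\rho^{-i/2}$.

Let $A'$ be the Taylor polynomial of $A$ of degree $r-1$ at the center of $Q$. On the polydisc it differs from its constant term by $O(\rho^{1/2})$, and $|A-A'|\le(C\rho^{1/2})^r$ on $Q^*$. Admissibility gives $r\log(1/\rho)\ge cL$, which proves \eqref{eq:delta}.

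\subsection{Signs and the lower bound}
Assume \eqref{eq:NQ} and \eqref{eq:delta}. We follow the strategy of \cite{DF1}, with Lemma \ref{lem:approx} in place of analyticity.

By \ref{F1} and \eqref{eq:norm}, there is a constant $K$ such that $|U|\ge e^{-Ks}$ on three quarters of any normalized cube $q$ with $N(U,q)\le s$, $s\ge1$. Take $s=c_1L$, with $c_1$ so small that $\delta\le e^{-2Ks}$. Applying \ref{F3} a bounded number of times, we find in each $Q$ a cube $q$ with $\ell(q)\ge c\rho$ and $N(U,q)\le s$. Normalize it. Lemma \ref{lem:approx} gives a polynomial $P$ of degree at most $D\asymp L$ with $|U-P|\le Ce^{-2Ks}$.

In the normalized coordinates, the length $1/\mu$ is comparable to $1/D$. Fix a large $R$ and apply Lemma \ref{lem:poly} to $P$, with $\e=\frac14$. On half of $q$ both its conclusion and the inequality $|U|\ge e^{-Ks}$ hold. At those points its conclusion passes from $P$ to $U$, with a different constant. The factor $e^{\mu t}$ changes by a bounded ratio over a length $R/\mu$. Projecting to $M$ and collecting all the cubes $Q$, we obtain a set $G\subset M$ of volume at least $c$ such that
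\begin{equation}\label{eq:mean}
\mu^n\int_{B(x,R/\mu)}u^2\le C\,u(x)^2\qquad\text{for }x\in G.
\end{equation}

For large $k$ and $x\in G$, the ball $B(x,R/\mu)$ contains two balls of radius $c/\mu$ on which $u$ is positive and negative, respectively. Indeed, otherwise we dilate by $\mu$, divide by $u(x)$ and use \eqref{eq:mean} to pass to a $\mC^1_{loc}$ limit along a sequence $k\to\infty$. The limit is nonnegative, equals $1$ at the origin, and solves a Helmholtz equation with constant coefficients and eigenvalue $1$ on a ball of radius $R$. This is impossible once a smaller ball has first Dirichlet eigenvalue less than $1$, which is how we choose $R$.

Since $\vol(G)\ge c$, there are $c\mu^n$ disjoint balls $B(x,R/\mu)$ with $x\in G$. This proves \eqref{eq:S}. In each of them, every coordinate segment joining the two smaller balls meets the nodal set. So the nodal set has measure at least $c\mu^{1-n}$ there, which proves the lower bound in \eqref{eq:Y}.

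It remains to consider finitely many positive eigenvalues. Their normalized eigenfunctions form a compact set. On this set, unique continuation together with \ref{F4} and \ref{F5} gives a uniform upper bound. Each of these functions changes sign near any of its zeros, so compactness gives uniform lower bounds too. The proof of Theorem \ref{thm:main} is complete. \qed

\subsection{Prevalence: Proof of Corollary \ref{cor:prev}}
For $(i)$, take $\omega\equiv r+1$. For $(ii)$, take an unbounded admissible $\omega$ such that $\omega(\log k)\le\inf\{\log\Theta(\lambda)\colon\lambda\ge k^{1/n}\}$ for large $k$.

Let $\mathcal G$ be the set of $f$ with the following property: for some integer $C$ and all $k\ge C$, the metric $e^{2f}g_0$ satisfies $\gap_k\ge e^{-CL}$ and \eqref{eq:doub} for all $p$. Eigenvalues, and simple eigenfunctions up to sign, depend continuously on $f$. Hence $\mathcal G$ is a countable union of closed sets. Proposition \ref{prop:gap} and Theorem \ref{thm:doub}, applied to $e^{2f}g_0$ in place of $g_0$, show that $\P\{f+\f\in\mathcal G\}=1$ for every $f$.

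The arguments of this section with $\delta=C\rho$ apply to every $f\in\mathcal G$. In case $(i)$ they give \eqref{eq:Y} and \eqref{eq:S}. In case $(ii)$ they give the upper bound with the extra factor $\omega(\log k)^\beta$, which is at most $C\Theta(\lambda_k)$ whatever $\beta$ is. \qed

\appendix
\section{Quantitative unique continuation}\label{app:uc}
Let $d=n+1$. In a chart of $M$, times $\R$, the harmonic functions of $g+dt^2$ are the solutions of
\[
\dv(A\nabla U)=0,\qquad A=\sqrt{\det g}\ (g^{-1}\oplus1).
\]
We fix finitely many charts, in which $A$ is uniformly elliptic and bounded in $\mC^2$. Balls and cubes in these coordinates are Euclidean and smaller than a fixed size. Cubes are closed, with sides parallel to the axes.

For a cube $Q$ of side $\ell(Q)$, let $Q^*$ be the concentric cube of side $50d\,\ell(Q)$. The \emph{doubling index} of a nonzero solution in $Q^*$ is
\[
N(U,Q)=\sup_{x\in Q,\ 0<r\le\ell(Q)}\log\frac{\sup_{B(x,10dr)}|U|}{\sup_{B(x,r)}|U|}.
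\]
It does not increase when $Q$ is replaced by a subcube. The $(d-1)$-dimensional \emph{content} of a set is the infimum of $\sum_ir_i^{d-1}$ over its countable covers by balls of radii $r_i$.

We use the following known results. Their constants depend only on $d$, on the ellipticity and Lipschitz bounds of $A$, and on $m>0$ where it appears.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} (Logunov--Malinnikova \cite{LM2}.) Let $U$ be a solution in $B(x,2r)$ with $|U|\le1$. If $|U|\le\e$ on a subset of $B(x,r)$ of volume at least $mr^d$, then $|U|\le C\e^\gamma$ on $B(x,r)$, where $\gamma\in(0,1)$.
\item\label{F2} (Logunov--Malinnikova \cite{LM2}.) Let $U$ be a solution in $B(x,2r)$ with $|\nabla U|\le1$. If $|\nabla U|\le\e$ on a subset of $B(x,r)$ of $(d-1)$-dimensional content at least $mr^{d-1}$, then $|\nabla U|\le C\e^\gamma$ on $B(x,r)$.
\item\label{F3} (Logunov \cite{Lo1}; see \cite{LM2} for this form.) There are $N_0\ge1$ and an integer $\nu\ge2$ such that, if $Q$ is divided into $\nu^d$ equal cubes $q$, at most $\frac12\nu^{d-1}$ of them have $N(U,q)>\max(\frac12N(U,Q),N_0)$.
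\item\label{F4} (Hardt--Simon \cite{HS}; see also \cite{NV}.) For every $s$ there is $C(s)<\infty$ such that $N(U,Q)\le s$ implies $\mH^{d-1}(\{U=0\}\cap Q)\le C(s)\,\ell(Q)^{d-1}$.
\item\label{F5} (Almost monotonicity of the frequency, Garofalo--Lin \cite{GL}.) We have
\[
N(U,Q)\le C\log\frac{\sup_{Q^*}|U|}{\sup_Q|U|}+C.
\]
\end{enumerate}

\section{A lemma on polynomials}\label{app:poly}
The following statement and the idea of its proof are due to Donnelly and Fefferman \cite{DF1}.

\begin{lemma}\label{lem:poly}
Given $\e>0$ and $R\ge1$, there is $C$ with the following property. If $P$ is a real polynomial of degree at most $D$ on $\R^d$, $D\ge1$, then for all $x$ in the unit cube outside a set of volume $\e$, the mean of $P^2$ over $x+[-R/D,R/D]^d$ is at most $CP(x)^2$.
\end{lemma}
\begin{proof}
Let $p\ne0$ be a real polynomial of one variable, of degree at most $2D$, with complex roots $z_i$. From $\log|1+w|\le\mathrm{Re}\,w+\frac12|w|^2$ we get, for real $x$ and $h$,
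\[
\log\Big|\frac{p(x+h)}{p(x)}\Big|\le h\sum_i\mathrm{Re}\frac1{x-z_i}+\frac{h^2}2\sum_i\frac1{|x-z_i|^2}.
\]
Up to a constant, the first sum is the Hilbert transform of a positive measure of mass at most $2D$. By the weak type inequality, its modulus exceeds $T$ on a set of length at most $CD/T$.

For the second sum, remove the intervals $|x-\mathrm{Re}\,z_i|\le1/T$. Its integral over the rest of the line is at most $4DT$, so it exceeds $T^2$ on a set of length at most $8D/T$.

Taking $T=CdD/\e$, we obtain $|p(x+h)|\le C|p(x)|$ for all $|h|\le R/D$, except for $x$ in a set of length $\e/d$.

Now let $P_0=P^2$, and let $P_i$ be the mean of $P_{i-1}$ over translations by $h\in[-R/D,R/D]$ in the $i$-th variable. These are nonnegative polynomials of degree at most $2D$. By the one-dimensional estimate and Fubini's theorem, $P_i\le CP_{i-1}$ outside a subset of the cube of volume $\e/d$. Combining these inequalities for $i=1,\dots,d$ proves the lemma.
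\end{proof}

\end{document}
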